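# Weak hyperbolization for Poincaré duality groups with a quadratic isoperimetric inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional Poincaré duality group satisfying a quadratic isoperimetric inequality is word hyperbolic or contains $\mathbb Z^2$. In particular, this holds for all automatic and all semihyperbolic $PD_3$ groups.

## 1. Introduction

Gabai and Kazez [GK] proved that a closed atoroidal 3-manifold with a genuine lamination has word hyperbolic fundamental group. The question behind their work is whether, in dimension three, $\mathbb Z^2$ is the only obstruction to negative curvature. For manifolds, Perelman's geometrization theorem answers it. The group-theoretic form has remained open (see [KK], [FLW]).

**Weak Hyperbolization Conjecture.** A $PD_3$ group that does not contain $\mathbb Z^2$ is word hyperbolic.

Together with Cannon's conjecture, this is the atoroidal case of Wall's question whether every $PD_3$ group is a 3-manifold group.

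The best previous results that I know assume a specific geometry. Kapovich and Kleiner [KK] proved the conjecture for CAT(0) groups. A recent preprint [PQ] proves the same alternative for hierarchically hyperbolic groups. Without the $PD_3$ hypothesis the alternative fails even for CAT(0) groups, by an example of Martelli [Ma].

We assume only an isoperimetric inequality. All chains have coefficients in $\mathbb F=\mathbb Z/2$. A $PD_3$ group $G$ has a finite symmetric generating set $S$ for which the complex $X$, obtained by filling every 3-cycle of the Cayley graph with a triangle, has $H_1(X)=0$. Our hypothesis is:

**(Q)** There is $C$ such that every 1-cycle $z$ in $X$ bounds a 2-chain with at most $C|z|^2$ triangles.

This holds if $G$ has at most quadratic Dehn function. We do not assume that $G$ is finitely presented.

**Theorem A.** *A $PD_3$ group satisfying (Q) is word hyperbolic or contains $\mathbb Z^2$.*

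**Corollary B.** *Let $G$ be a $PD_3$ group without $\mathbb Z^2$. If $G$ is automatic, or semihyperbolic, or more generally has a bounded combing by quasigeodesics, then $G$ is word hyperbolic with boundary $S^2$.*

These groups have at most quadratic Dehn function [E], and the boundary is identified in [BM].

Theorem A contains the theorem of Kapovich and Kleiner. By geometrization and [E], (Q) holds for every closed aspherical 3-manifold group other than those of Nil and Sol manifolds. We do not prove the conjecture without (Q). Theorem A shows that the conjecture is equivalent to the assertion that $PD_3$ groups without $\mathbb Z^2$ satisfy (Q).

**Outline.** Section 3 treats amenable groups. In a nonamenable counterexample, we construct an invariant measure on minimal cuts ("walls") of quadratic growth (§4). Approximate group theory shows that independent walls, and their intersections, cannot overlap substantially (§5). Nonamenability shows that $n$ walls cut out only $O(n)$ large regions, and this bounds the number of pairwise crossing walls (§6). The walls are then organized in ordered families, which leads to a contradiction (§7).

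**Borrowed ideas.** Invariant measures obtained as limits of least area surfaces appear in [Ga] and [MO]. Transporting isoperimetric inequalities through duality follows [KiK]. The exchange argument for cuts is in the tradition of Dunwoody, with long-range weights as in the theory of nonlocal perimeters. Section 7 uses ideas from the Rips theory of $\mathbb R$-trees.

## 2. Preliminaries

From now on, **$G$ is a $PD_3$ group that satisfies (Q), is not hyperbolic, and does not contain $\mathbb Z^2$.** We seek a contradiction.

The letters $C$ and $\kappa$ denote large and small positive constants that may change from line to line. We use the left-invariant word metric, write $B_r=B(1,r)$, and write $U^{+R}$ for the $R$-neighbourhood of $U$.

We use the following results.

* **Centralizers** [Ca]. In a $PD_3$ group without $\mathbb Z^2$, the centralizer of each nontrivial element is infinite cyclic. As $G$ is torsion-free, each nontrivial element therefore lies in a unique maximal cyclic subgroup, and these subgroups are malnormal.
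* **Undistorted cycles** [HM, Proposition 5.1]. A connected non-hyperbolic graph contains arbitrarily long 18-bi-Lipschitz embedded cycles.
* **Balog–Szemerédi–Gowers** [T, §5]. Suppose $|V|,|\Lambda|\le Kn$ and at least $n^2/K$ pairs $(x,g)\in V\times\Lambda$ have $xg\in V$. Then there are an $O_K(1)$-approximate group $\mathcal A$ of size $O_K(n)$ and an element $x$ with $|V\cap x\mathcal A|\ge n/O_K(1)$.
* **Approximate groups** [BGT]. A finite $K$-approximate group is covered by $O_K(1)$ left cosets of a finite-by-nilpotent subgroup. In our $G$, such a subgroup is cyclic.

Here a $K$-approximate group is a symmetric set $\mathcal A\ni1$ such that $K$ left translates of $\mathcal A$ cover $\mathcal A^2$.

Put $\mathsf C_i=C_i(X)$ for $i\le2$ and $\mathsf C_3=\ker\partial_2$. This is a resolution of $\mathbb F$ by finitely generated projective $\mathbb FG$-modules. In degrees at most 2, its dual $\mathsf C^*$ consists of finitely supported cochains. The cohomology of $\mathsf C^*$ is $\mathbb F$ in degree 3 and zero otherwise. Hence there are equivariant chain homotopy inverses
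$$\varphi:\mathsf C_*\to\mathsf C^{3-*},\qquad \psi:\mathsf C^{3-*}\to\mathsf C_* .$$
Realize $\mathsf C_3$ and $\mathsf C^3$ as summands of finitely generated free modules, so that every element has a support and a size $|\cdot|$. Equivariant maps move supports a bounded distance and increase sizes by at most a bounded factor.

We identify cochains, finite or not, with sets of cells. Thus $\delta Q$ is the set of edges leaving a vertex set $Q$. Every 1-cocycle has this form. For an edge set $c$, let $c[U]$ be the set of its edges with both endpoints in $U$. Put $c[r]=c[B_r]$ and $v_Q(r)=|\delta Q[r]|$.

**Lemma 2.1.** *Every cocycle $b\in\mathsf C^2$ equals $\delta c$ for some $c$ with $|c|\le C|b|^2$.*

*Proof.* Write $\psi b=\partial s$ with $|s|\le C|b|^2$. If $h$ is the homotopy between $\varphi\psi$ and the identity, take $c=\varphi s+hb$. ∎

Call an edge set $T$ *tight* if $|c|\le3|c'|$ whenever $c\subset T$ and $c'$ are finite and $\delta c=\delta c'$. Then
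$$|c|\le C|\delta c|^2\quad\text{for all finite }c\subset T.\tag{2.1}$$

**Lemma 2.2.** *If $T$ is tight, $x$ is a vertex of $T$, and $\delta T$ misses $B(x,r)$, where $r\ge 1$, then $|T[B(x,r)]|\ge\kappa r^2$.*

*Proof.* Let $T_s=T[B(x,s)]$. For $1\le s<r$, each triangle of $\delta T_s$ contains an edge of $T_{s+1}\setminus T_s$. By (2.1), $|T_{s+1}|\ge|T_s|+\kappa|T_s|^{1/2}$. Iterate. ∎

**Lemma 2.3 (gap).** *If $G$ is nonamenable, there is $\varepsilon>0$ with the following property. If $r\ge2$ is an integer and $v_Q(4r)\le\varepsilon r^2$, then $Q\cap B_r$ or $B_r\setminus Q$ has at most $Cv_Q(4r)$ elements.*

*Proof.* Put $v=v_Q(4r)$. For some $s\in[2r,4r)$, the set $c=\delta Q[s]$ satisfies $|\delta c|\le Cv/r$. Its coboundary misses $B_{2r-1}$.

Let $c'$ be a smallest edge set with $\delta c'=\delta c$. It is tight, $|c'|\le v$, and $|c'|\le C\varepsilon^2r^2$. For small $\varepsilon$, Lemma 2.2 shows that $c'$ has no edge in $B_r$.

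Write $c+c'=\delta U$ with $U$ finite. Nonamenability gives $|U|\le Cv$. On the connected graph $B_r$ we have $\delta U=\delta Q$, so there $U$ agrees with $Q$ or with its complement. ∎

## 3. The group is not amenable

We first prove a coarse form of the topological Radon theorem of Bajmóczy and Bárány.

**Lemma 3.1.** *There is $D$ such that every augmentation-preserving chain map from the 4-simplex to $\mathsf C_*$ sends some two disjoint faces to chains whose supports are at distance at most $D$.*

*Proof.* Let $\mathcal D=\mathrm{Hom}_{\mathbb F}(\mathsf C_*\otimes_{\mathbb F}\mathsf C_*,\mathbb F)$, which is acyclic in positive degrees. Let $\mathcal N$ be the subcomplex of forms supported within bounded distance of the diagonal, and put $\mathcal Q=\mathcal D/\mathcal N$. These constructions are additive, so statements about projective modules can be checked on free ones.

If the first factor is replaced by the module $\mathbb FG$, the map $\beta\mapsto(g\mapsto\beta(g,g\,\cdot))$ identifies the near-diagonal forms with $\mathbb F^G\otimes\mathsf C^*$. The cohomology of this complex is $\mathrm{Hom}_{\mathbb F}(\mathbb FG,\mathbb F)$, in degree 3. Taking cohomology first in the second variable therefore gives
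$$H^j(\mathcal N)=H^{j-3}(\mathrm{Hom}_{\mathbb F}(\mathsf C_*,\mathbb F)),$$
which vanishes for $j\neq3$. So $H^i(\mathcal Q)=0$ for $i\ge3$.

Let $\iota$ swap the factors. A form that is symmetric far from the diagonal equals, there, $(1+\iota)$ applied to its upper triangular part. Thus there is an exact sequence
$$0\to\mathcal Q^\iota\to\mathcal Q\xrightarrow{1+\iota}\mathcal Q^\iota\to0 .$$
The connecting map $H^i(\mathcal Q^\iota)\to H^{i+1}(\mathcal Q^\iota)$ is injective for $i\ge3$, and $\mathcal Q$ vanishes above degree 6. Hence $H^3(\mathcal Q^\iota)=0$.

Let $u$ be the product of the two augmentations. We can successively solve
$$(1+\iota)\theta_0=u,\quad(1+\iota)\theta_1=\delta\theta_0,\quad(1+\iota)\theta_2=\delta\theta_1$$
in $\mathcal Q$, and then correct $\theta_2$ by an invariant cochain so that $\delta\theta_2=0$. Lift the $\theta_i$ to $\mathcal D$. For some $D$, the equations hold on pairs of chains more than $D$ apart.

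If the lemma failed for this $D$, the equations would pull back to the complex of pairs of disjoint faces of the 4-simplex. That complex is a 3-sphere, so it has a vertex $e_0$ and chains $e_1,e_2,e_3$ with $\partial e_i=(1+\iota)e_{i-1}$. Then
$$1=u(e_0)=\theta_0(\partial e_1)=\theta_1(\partial e_2)=\theta_2(\partial e_3)=0.\qquad∎$$

**Proposition 3.2.** *$G$ is not amenable.*

*Proof.* We use the inequality of [CS]: $|U|\le Cr|\delta U|$ whenever $|B_r|\ge2|U|$. Since $G$ is one-ended, its growth is at least quadratic, so $|U|\le C|\delta U|^2$. Applying $\varphi$ and $\psi$ gives $|a|\le C|\partial a|^2$ for $a\in\mathsf C_3$.

Consider an induced subgraph with $n\ge2$ vertices and Cheeger constant $h>0$. By Cheeger's inequality, its symmetric lazy random walk has all transition probabilities at least $1/(2n)$ after $\ell\le Ch^{-2}\log n$ steps. Choose five independent uniform vertices, and join each pair by a conditionally independent random walk bridge of length $\ell$. Each bridge visits a given vertex with probability at most $C\ell/n$.

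Fill the ten triangles by a fixed rule using (Q), and then fill the five tetrahedra. This defines a chain map from the 4-simplex, since $\partial$ is injective on $\mathsf C_3$. All images have size at most $C\ell^4$. Disjoint faces have independent images, and one of any two disjoint faces has dimension at most one. Lemma 3.1 gives $1\le C\ell^5/n$. Therefore $h\le Cn^{-1/11}$.

Cut repeatedly along sparsest cuts, charging each cut to its smaller side. This splits any finite $F\subset G$ into pieces of size at most $n$ by deleting at most $C|F|\sum_{j\ge0}(2^jn)^{-1/11}$ edges.

If $G$ were amenable, applying this to Følner sets would give, for every $n$, a nonempty $U$ with $|U|\le n$ and $|\delta U|\le Cn^{-1/11}|U|$. By [CS], $|B_r|\le Cr^{11}$. By Gromov's theorem [Gr], $G$ would be virtually nilpotent. Being one-ended, it would contain $\mathbb Z^2$. ∎

## 4. An invariant measure on walls

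Choose symmetric weights $w(g)>0$ for $g\ne1$, with $w=1$ on $S$ and $\sum_{|g|\ge2}|g|w(g)\le1$. For disjoint $U,V\subset G$ put $w(U,V)=\sum_{x\in U,y\in V}w(x^{-1}y)$.

Let $\Omega$ be the space of nonempty proper subsets of $G$, with the product topology. For $A\in\Omega$ write $A^+=A$ and $A^-=G\setminus A$. The *wall* $W(A)$ is the vertex set of $\delta A$. Put $Y_R=\{A:1\in W(A)^{+R}\}$ and $Y=Y_0$.

Let $f:G\to\mathbb Z^2$ be 1-Lipschitz for the sup norm, and extend it affinely over $X$. For a finite edge set $c$ and $y\in\mathbb Z^2$, let $\deg_c(y)$ be the parity of the number of triangles of $\psi c$ whose images contain $y+(\frac12,\frac14)$. Put $\Phi(y)=\{e:\deg_{\{e\}}(y)=1\}$. Then:

* $\deg_c(y)=|\Phi(y)\cap c|\bmod2$, and edges of $\Phi(y)$ map within distance $C$ of $y$;
* if $\deg_c$ differs at adjacent points $y,y'$, some triangle of $\delta c$ maps within distance $C$ of $y$.

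We take $f$ modulo translations, normalized by $f(1)=0$ unless otherwise indicated.

**Proposition 4.1.** *There are $M$ and an ergodic $G$-invariant measure $\nu$ on pairs $(A,f)$, whose projection $\mu$ to $\Omega$ has $0<\mu(Y)<\infty$, such that almost everywhere:*

* **(W1)** *$w(U,A^\mp)\le w(U,A^\pm\setminus U)$ for all finite $U\subset A^\pm$;*
* **(W2)** *$\delta A$ is tight;*
* **(W3)** *at most $(M+o(1))\rho^2$ edges of $\delta A$ map into $[-\rho,\rho]^2$, as $\rho\to\infty$;*
* **(W4)** *$|\Phi(y)\cap\delta A|$ is odd for every $y$.*

*Proof.* Take an 18-bi-Lipschitz cycle $z$ of large length $L$. Divide it into four consecutive arcs $z_1,\dots,z_4$ of almost equal length. Put $\ell=\lfloor L/100\rfloor$ and
$$f=\big(\min(d(\cdot,z_1),\ell),\ \min(d(\cdot,z_2),\ell)\big).$$
Then $f(z)$ runs around the boundary of $[0,\ell]^2$ with degree one.

*Minimal fillings.* Fix a geodesic word for each $g$. For an edge set $c$, let $c(x,g)\in\{0,1\}$ be the parity of $c$ along that word, read from $x$. For finite $c$ put
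$$P(c)=\sum_x\sum_{g\ne1}w(g)c(x,g)=2|c|+P'(c).$$
The term $P'$ is subadditive and $0\le P'(c)\le|c|$.

Let $T$ minimize $P$ subject to $\delta T=\varphi z$. A minimizer exists. Indeed, call edges adjacent when they share a triangle. Deleting a component of $T$ that does not meet $\varphi z$ decreases $P$, and only finitely many sets of bounded size have no such component.

By Lemma 2.1, $|T|\le CL^2$. Comparison with $T+c+c'$ shows that $T$ is tight. Comparison with $T+\delta U$ gives
$$\sum w(g)\big(1-2T(x,g)\big)\ge0\tag{4.1}$$
for finite $U$, where the sum is over the $(x,g)$ with exactly one of $x,xg$ in $U$.

*Good fibres.* The chain $\psi T$ fills $z$ after a correction supported near $z$. So $\deg_T=1$ on $[\ell/4,3\ell/4]^2$. Call $y$ *good* if, for every $\rho\ge1$, at most $M\rho^2$ edges of $T$ map into $y+[-\rho,\rho]^2$. By the Hardy–Littlewood maximal inequality, we can fix $M$ independently of $L$ so that this middle square has at least $\kappa L^2$ good points.

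For these points, $\Phi(y)\cap T$ has bounded odd cardinality. Given $R$, divide it into *$R$-clusters* by joining edges at distance at most $R$. Some cluster is odd.

*The limit.* On the locally compact space of pairs (nonempty edge set, Lipschitz map), give mass $L^{-2}$ to each translate of $(T,f)$. These invariant measures are uniformly bounded on compact sets. Take a vague limit. Tightness and (4.1) are closed conditions, so they persist. Since $|\delta T|=O(L)$, almost every limiting edge set is a cocycle $\delta A$, and (4.1) becomes (W1).

Let $\mathcal K_R$ be the set of pairs having a good point $y$ for which an odd $R$-cluster of the fibre has $1$ as a vertex. Necessarily $|y|\le C$. Each $\mathcal K_R$ is compact, and has limiting measure at least $\kappa$, independently of $R$. They all lie in one compact set. Hence a set of positive measure lies in infinitely many $\mathcal K_R$.

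On that set (W3) holds and some whole fibre $\Phi(y)\cap\delta A$ is odd. Since $\delta A$ is a cocycle on which $f$ is proper, this parity is independent of $y$. This is (W4).

Restrict to the invariant set where (W1)–(W4) hold, lift to the two choices of $A$, and take an ergodic component. ∎

By Lemma 2.2 and (W3), almost every wall has quadratic growth.

The *quadrants* of $A,A'$ are the four sets $A^\pm\cap A'^\pm$. We say that $A$ and $A'$ *cross* if all four are nonempty.

**Lemma 4.2 (expansion).** *Let $A,A'$ satisfy (W1), where $A=A'$ is allowed. Let $Q,Q^{\rm op}$ be opposite quadrants. For finite $F\subset Q$ and $R\ge1$,*
$$|Q\cap F^{+R}|\ge\kappa R\,w(F,Q^{\rm op}).$$

*Proof.* For finite $U\subset Q$, add the inequalities (W1) for $A$ and $A'$. The terms involving the other two quadrants cancel, leaving $w(U,Q^{\rm op})\le w(U,Q\setminus U)$. Sum this over $U=Q\cap F^{+j}$ for $0\le j<R$. A pair $(x,y)$ occurs on the right at most $d(x,y)$ times, and $\sum|g|w(g)<\infty$. ∎

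In particular, the quadrants of a crossing pair are infinite. Taking $A=A'$ and using Lemma 2.2 gives
$$|A^\pm\cap B_r|\ge\kappa r^3\tag{4.2}$$
once $r$ is large compared with $1+d(1,W(A))$.

## 5. Independent walls do not overlap

Let $G$ preserve a $\sigma$-finite measure $m$ on a space $\Xi$. For $Z\subset\Xi$ put
$$Z(\xi)=\{g:g^{-1}\xi\in Z\},\qquad N_Z(\xi,r)=|Z(\xi)\cap B_r|.$$
For example, $Y_R(A)=W(A)^{+R}$. The next lemma is a form of the mass transport principle [AL].

**Lemma 5.1.** *For measurable $F\ge0$,*
$$\int_Z\frac{\sum_{g\in B_r}F(g^{-1}\xi)}{N_Z(\xi,2r)}\,dm\le\int F\,dm .$$
*In particular, if $m(Z')<\infty$, then $Z'(\xi)$ is finite for almost every $\xi$ for which $Z(\xi)$ is finite and nonempty.*

*Proof.* Substitute $\xi=g\zeta$. There are $N_Z(\zeta,r)$ elements $g\in B_r$ with $g\zeta\in Z$, and each has $N_Z(g\zeta,2r)\ge N_Z(\zeta,r)$. For the last assertion take $F=1_{Z'}$, apply Fatou's lemma, and translate. ∎

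Call an infinite cyclic subgroup $\langle t\rangle$ *periodic* for $\Xi$ if it preserves a set of finite positive measure. The maximal cyclic subgroup containing it is then periodic too. If $\langle t\rangle$ is not periodic, the mean ergodic theorem gives
$$\frac1N\sum_{|a|\le N}1_{t^aZ}\to0\quad\text{in }L^2,\text{ whenever }m(Z)<\infty.\tag{5.1}$$

**Lemma 5.2.** *Suppose $m(Z)<\infty$ and $Z(\xi)$ is infinite for almost every $\xi\in Z$. Suppose that along a sequence $r\to\infty$ there are numbers $n=n(r)\ge1$ and sets $Z_r\subset Z$ with*
$$N_Z(\cdot,8r)\le n\ \text{ on }Z_r,\qquad\sum_{g\in B_r}m(Z_r\cap gZ)^{3/2}\ge\kappa n .$$
*Then some periodic maximal cyclic subgroup $H$ satisfies $\limsup|H\cap B_{6r}|/n>0$.*

*Proof.* **Step 1: an approximate group.** Put $p(g)=m(Z_r\cap gZ)$. Then $p\le m(Z)$ and $\sum_{B_r}p\le m(Z)n$. For a small fixed $\kappa_0$, the set $\Lambda=\{g\in B_r:p(g)\ge\kappa_0\}$ therefore has $|\Lambda|\le Cn$ and $\sum_\Lambda p\ge\kappa n$. So there is $Z'_r\subset Z_r$, of measure at least $\kappa$, on which $|Z(\xi)\cap\Lambda|\ge\kappa n$.

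By Lemma 5.1, $N_{Z'_r}(\xi,2r)\ge\kappa n$ on a subset $Z''_r\subset Z'_r$ of at least half the measure. For $\xi\in Z''_r$ and $V_0=Z(\xi)\cap B_{3r}$, at least $\kappa n^2$ pairs $(x,g)\in V_0\times\Lambda$ have $xg\in V_0$. The two theorems on approximate groups give $V\subset V_0$, contained in a left coset of a maximal cyclic group $H_r$, with
$$|V|\ge\kappa_1n,\qquad|D^3|\le Cn,\quad\text{where }D=V^{-1}V.$$
The constants are independent of $r$ and $\xi$.

**Step 2: choosing $\xi$.** Let $Z_{\rm bad}$ be the union of the following countably many subsets of $Z$:

* for each $i\ge1$, the set where $N_Z(\xi,R_i)<i$;
* for each $i\ge1$ and each nonperiodic $\langle t\rangle$, the set where at least $N_{t,i}/i$ exponents $|a|\le N_{t,i}$ have $t^a\in Z(\xi)$.

By the hypothesis and (5.1), suitable choices of $R_i$ and $N_{t,i}$ make $m(Z_{\rm bad})$ as small as we wish. By Lemma 5.1 we can then choose $\xi\in Z''_r$ so that at most a quarter of $V$ lies in $Z_{\rm bad}(\xi)$.

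Pass to a subsequence along which $D$ converges pointwise to a set $L\subset G$. If $L$ were finite, then for fixed $i$ and large $r$ every $R_i$-ball would contain at most $|L|$ points of $V$. Counting nearby points of $Z(\xi)$ would give $\frac34i\kappa_1n\le|L|n$ for all $i$. So $L$ is infinite.

A nontrivial element of $L$ eventually lies in $H_r$. Hence $H_r$ is eventually a fixed group $H=\langle t\rangle$, and $|H\cap B_{6r}|\ge|D|\ge\kappa_1n$.

**Step 3: periodicity.** Identify $H$ and the coset containing $V$ with $\mathbb Z$. We first show that $L$ has bounded gaps, as in a theorem of Fish [Fi].

Suppose distinct elements of a finite set $J\subset L+L$ never differ by an element of $L$. For large $r$ the sets $V+j$, $j\in J$, are disjoint subsets of $V+D+D$. So $|J|\le C$. A maximal such $J$ satisfies $L+L\subset L+J$. Choose $a\in L$ with $a>\max_{j\in J}|j|$. Then every $l\in L$ has some $l'\in L$ with $0<l'-l<2a$. Since $L$ is symmetric, $L+[0,2a]=\mathbb Z$.

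For each fixed $N$ and large $r$ it follows that
$$|V+[-N,N]|\le|V+D+[0,2a]|\le C_1|V|,$$
with $C_1$ independent of $N$. Partition $\mathbb Z$ into intervals of $N$ integers. At least half of $V$ lies in intervals containing at least $N/(2C_1)$ points of $V$. If $H$ were not periodic, taking $i\ge2C_1$ and $N=N_{t,i}$ would put all these points in $Z_{\rm bad}(\xi)$, a contradiction. ∎

**Proposition 5.3.** *No cyclic subgroup is periodic for $(\Omega,\mu)$.*

*Proof.* Suppose a maximal cyclic group $H=\langle t\rangle$ preserves $E$, with $0<\mu(E)<\infty$.

**Step 1: some $s\notin H$ has $\mu(E\cap sE)>0$.** Suppose not. By ergodicity, the sets $gE$, $g\in G/H$, partition $\Omega$ modulo null sets, and $E(A)=H$ for almost every $A\in E$. After conjugating, assume $\mu(E\cap Y)>0$. Lemmas 5.1 and 2.2 give $|H\cap B_{2r}|\ge\kappa r^2$. Therefore $|t^a|/a\to0$.

Fix a small $\eta>0$. Choose $R$ with $\mu\{A\in Y:d(1,E(A))>R\}\le\eta$. Give each vertex the weight $\omega(x)=\eta+2\cdot1_{x\notin H^{+R}}$. We claim that every path satisfies
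$$d(x_0,x_k)\le\sum_{i=1}^k\omega(x_i)+C_\eta.\tag{5.2}$$

To see this, project each visit to $H^{+R}$ to a nearest point of $H$. If successive visits are separated by $q\ge2R+1$ outside vertices, the corresponding increment in $H$ has length at most $q+1+2R\le2q$. All other increments have length at most $4R+1$. Since $H$ is abelian, we may collect the latter into one element $t^a$ with $|a|\le C_Rk$. Its length is at most $\eta k+C_\eta$. The initial and final portions of the path are paid for by their outside vertices. This proves (5.2).

By Lemma 5.1 and quadratic growth, for every large $r$ some $A\in E\cap Y$ satisfying (W2) has
$$\sum_{x\in W(A)\cap B_{3r}}\omega(x)\le C\eta r^2,$$
with $C$ independent of $\eta$. For $0\le\rho\le r$, let $U_\rho$ be the set of vertices reachable from $W(A)\cap B_r$ by a path in $W(A)$ of weight at most $\rho$, not counting the initial vertex. By (5.2), $U_\rho\subset B_{3r-1}$.

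Each triangle in the coboundary of $c_\rho=\delta A[U_\rho]$ contains an edge from some $x\in U_\rho$ to some $y\in W(A)\setminus U_\rho$. A given edge plays this role for a set of $\rho$ of length at most $\omega(y)$. Hence some $\rho$ has $|\delta c_\rho|\le C\eta r$. But $|c_\rho|\ge\kappa r^2$, contradicting (2.1) for small $\eta$.

**Step 2.** Let $\beta=\mu(E\cap sE)>0$. Then $\mu(E\cap gE)=\beta$ for all $g\in HsH$. Choose $E'\subset E$ with $\mu(E\setminus E')\le\beta/4$, contained in some $Y_R$, and on which $N_{Y_R}(\cdot,r)\le Cr^2$ for all $r\ge1$. Then $\mu(E'\cap gE')\ge\beta/2$ for $g\in HsH$.

Put $P_r=H\cap B_r$. By malnormality, $|P_rsP_r|=|P_r|^2$. So
$$\tfrac\beta2|P_r|^2\le\sum_{|g|\le2r+|s|}\mu(E'\cap gE')\le Cr^2 .$$
Thus *every* periodic maximal cyclic subgroup meets $B_r$ in $O(r)$ points.

On the other hand, $|P_r|\ge\kappa r$. Also $E'(A)$ is infinite almost everywhere on $E'$, by Lemma 5.1, because walls are infinite. So Lemma 5.2 applies to $Z=Z_r=E'$, with radius $2r+|s|$ and $n=Cr^2$. It produces a periodic maximal cyclic subgroup of at least quadratic growth along a sequence of radii. This is a contradiction. ∎

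There is also no periodic subgroup for $(\Omega^2,\mu^2)$, since the marginal of an invariant set of finite measure is an invariant integrable function. Moreover, $\mu$ has no atoms. An atom $A$ would have $g^{-1}A\in Y$ for infinitely many $g$, and hence a nontrivial stabilizer.

Define the *contact sets*
$$K_R(A,A')=W(A)^{+R}\cap W(A')^{+R}.$$
These are the sets $Z(\xi)$ for $Z=Y_R^2$ and $\xi=(A,A')$. A pair has *infinite contact* if some $K_R$ is infinite, and *finite contact* otherwise. By Lemma 5.1, for each Borel $Z\subset\Omega^2$ and almost every pair in $Z$ with infinite contact, $Z(A,A')$ is infinite.

**Corollary 5.4.** *Fix $R$ and let $r\to\infty$.*

1. *$|K_R(A_1,A_2)\cap B_r|/r^2\to0$ in measure on $Y_R^2$.*
2. *On the set of triples in $Y_R^3$ with pairwise infinite contact,*
$$\frac{|\bigcap_iW(A_i)^{+R}\cap B_r|}{\max_{i<j}|K_R(A_i,A_j)\cap B_{8r}|}\to0\quad\text{in measure.}$$

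*Proof.* (1) The sets $Z'\subset Y_R$ on which $N_{Y_R}(\cdot,r)\le Cr^2$ for all $r\ge1$ exhaust $Y_R$ as $C$ grows. The integral of $|K_R\cap B_r|$ over $Z'\times Z'$ is $\sum_{g\in B_r}\mu(Z'\cap gY_R)^2$. This is $o(r^2)$ by Lemma 5.2 and Proposition 5.3.

(2) Suppose that, for arbitrarily large $r$, the ratio is at least $\eta$ on a set of measure at least $\eta$. Let $Z\subset Y_R^2$ consist of the pairs with infinite contact. For $n$ a power of two, put
$$Z^n=\{\xi\in Z:\eta n/2\le N_Z(\xi,8r)\le n\}.$$
Then $\sum_n\mu^2(Z^n)\le C$.

Let $\mathcal T_n$ consist of our triples with denominator in $(n/2,n]$. All three pairs of such a triple lie in $Z^n$. The Loomis–Whitney inequality gives $\mu^3(\mathcal T_n)^{2/3}\le\mu^2(Z^n)$. Since $\sum_n\mu^3(\mathcal T_n)\ge\eta$, some $n$ has $\mu^3(\mathcal T_n)\ge\kappa$.

Apply Loomis–Whitney again, to the triples in $\mathcal T_n$ whose common intersection contains $g$. Summing over $g$ gives
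$$\sum_{g\in B_r}\mu^2(Z^n\cap gZ)^{3/2}\ge\kappa n.$$
Lemma 5.2 now gives a periodic subgroup for $\Omega^2$, a contradiction. ∎

## 6. Only boundedly many walls cross pairwise

### Generic sequences

Let $\mathcal S\subset\Omega^n$ have positive measure. Shrink it so that $\mathcal S\subset Y_{R_0}^n$ for some $R_0$, and so that it is constant on $\mathcal S$ which pairs cross and which have infinite contact. For a tuple $(A_i,f_i)$ and a radius $r$, write
$$W_i=W(A_i),\qquad K_{ij}=K_{R_0}(A_i,A_j)\cap B_{r/2},\qquad k_{ij}=|K_{ij}|\ge1 .$$
For an index set $I$ with $|I|\ge2$, let $k_I$ be the largest $k_{ij}$ with $i\ne j$ in $I$. Call $x\in W_i$ *$R$-regular* if the fibre $\Phi(f_i(x))\cap\delta A_i$, defined using $f_i$, lies in $B(x,R)$.

**Lemma 6.1.** *There is a sequence of tuples $(A_i,f_i)_{i\le n}$ over $\mathcal S$, satisfying (W1)–(W4), and of radii $r\to\infty$, along which the following hold for all fixed $D,R$.*

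* **(G1)** *At most $(M+o(1))D^2r^2$ edges of $\delta A_i$ map into $[-Dr,Dr]^2$ under $f_i$.*
* **(G2)** *$v_Q(Dr)=O(v_Q(r/2))$ for each Boolean combination $Q$ of the $A_i$.*
* **(G3)** *$|K_R(A_i,A_j)\cap B_{Dr}|=O(k_{ij})$ and $k_{ij}=o(r^2)$. Also $k_{ij}\to\infty$ for infinite contact, and $k_{ij}=O(1)$ for finite contact.*
* **(G4)** *If $A_i,A_j$ have infinite contact and $l\ne i,j$, then $|K_{ij}\cap W_l^{+R}|=o(k_{\{i,j,l\}})$.*
* **(G5)** *For each $\eta>0$ there is $R_1$ such that eventually at most $\eta r^2$ points of $W_i\cap B_r$ fail to be $R_1$-regular. Likewise, if $A_i,A_j$ cross, eventually at most $\eta k_{ij}$ points $x\in K_{ij}$ have $B(x,R_1)$ missing one of their quadrants.*

*Proof.* Sample the tuple from the normalized measure on $\mathcal S$, and each $f_i$ from its conditional law under $\nu$. Independently take $r=2^k$, with $k$ uniform in $[N,2N]$. We check the statements in probability as $N\to\infty$.

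Let $v$ be a nondecreasing, integer-valued, eventually positive function of at most quadratic growth. By telescoping, $\log(v(Dr)/v(r/2))$ has average bounded in terms of $D$, for large $N$. So the ratio is bounded in probability. This gives (G2), and the same doubling property for contact sets.

Statement (G1) is (W3). Statement (G3) follows from doubling, Lemma 5.1 and Corollary 5.4(1). Statement (G4) follows from (G3) if one of the three pairs has finite contact, and from (G3) and Corollary 5.4(2) otherwise.

In (G5), each exceptional condition, imposed at $x=1$, defines a set whose measure tends to zero as $R_1\to\infty$. Lemma 5.1 and doubling give the required bounds.

We have countably many requirements. Choose their constants so that the $j$-th fails with probability less than $2^{-j-1}$ for all large $N$. For each $N$, choose a sample satisfying all requirements for which $N$ is already large enough. ∎

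Fix such a sequence. Pass to a subsequence on which $v_Q(4r)/r^2$ converges for every Boolean combination $Q$. Call $Q$ *thin* if the limit is less than the $\varepsilon$ of Lemma 2.3, and *thick* otherwise.

If $Q$ is thin and lies in some $A_i^\pm$, then (4.2) excludes the second alternative in Lemma 2.3. So
$$|Q\cap B_r|=O(v_Q(4r)).\tag{6.1}$$
Together with (G2), this gives:

**(6.2)** If $Q\subset A_i^\pm$ and $v_Q(r)=o(r^2)$, every Boolean combination contained in $Q$ is thin.

An *$I$-cell* is a set $Q_\sigma=\bigcap_{i\in I}A_i^{\sigma_i}$, where $\sigma\in\{\pm\}^I$ and $|I|\ge2$. Each edge leaves at most two $I$-cells. By (G1),
$$\#\{\text{thick }I\text{-cells}\}\le32M|I|/\varepsilon.\tag{6.3}$$

### Thin cells

**Lemma 6.2.** *A thin $I$-cell $Q$ satisfies $v_Q(4r)+|Q\cap B_r|=O(k_I)=o(r^2)$.*

*Proof.* Fix $R$. For $i\in I$, let $F_i$ consist of the points of $Q\cap W_i\cap B_{r/2}$ at distance greater than $R$ from every $W_j$ with $j\in I\setminus\{i\}$. Then $A_i^{\sigma_i}\cap F_i^{+R}\subset Q\cap B_r$. Lemma 4.2 and (6.1) give $|F_i|\le Cv_Q(4r)/R$.

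Every edge of $\delta Q[r/2]$ has an endpoint in some $F_i$ or in some contact set $K_R$. Hence
$$v_Q(r/2)\le Cv_Q(4r)/R+O_R(k_I),$$
with $C$ independent of $R$. For large $R$, (G2) lets us absorb the first term. ∎

**Lemma 6.3 (corners).** *Let $Q=Q_\sigma$ be a thin $I$-cell. Suppose $i,j\in I$ and $A_i,A_j$ cross with infinite contact. Put $Q^{ij}=\bigcap_{l\in I\setminus\{i,j\}}A_l^{\sigma_l}$. Then $|K_{ij}\cap Q^{ij}|=o(k_I)$.*

*Proof.* Fix $\eta$, take $R_1$ from (G5), and then fix $R$. Discard from $K_{ij}\cap Q^{ij}$ the exceptional points of (G5), and the points within $R+R_1$ of another wall indexed by $I$. By (G4), at most $(\eta+o(1))k_I$ points are lost. Let $F$ be the remainder.

Put $P=A_i^{\sigma_i}\cap A_j^{\sigma_j}$ and $F'=P\cap F^{+R_1}$. Then $|F'|\ge|F|/|B_{R_1}|$, and each point of $F'$ is within $2R_1$ of $P^{\rm op}$. Also $P\cap F'^{+R}\subset Q\cap B_r$. Lemmas 4.2 and 6.2 give $|F|\le C(R_1)k_I/R$. Let $R\to\infty$ and then $\eta\to0$. ∎

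### A wall has only one sheet

**Lemma 6.4.** *Along the sequence, let $c\subset\delta A_i$ satisfy:*

* *(a) there is a cocycle $\tilde c$ with $|(c+\tilde c)[Dr]|=o(r^2)$ for every $D$;*
* *(b) on each ball missing the other walls, $c$ contains all or none of the edges of $\delta A_i$.*

*Then $\min\{|c[r]|,\ |(\delta A_i\setminus c)[r]|\}=o(r^2)$.*

*Proof.* Suppose both sizes are at least $\kappa r^2$ on a subsequence. By (G5) and (G3), there is $R$ such that each of the two edge sets has at least $\kappa r^2$ vertices in $B_r$ that are $R$-regular and more than $R$ from the other walls.

The map $f_i$ is boundedly many-to-one on $R$-regular points, because the fibres $\Phi(y)\cap\delta A_i$ are nonempty. By (b) and (W4), there is $\kappa_2>0$ such that, for every $s\ge2r$, the function $\deg_{c[s]}$ takes each of the values 0 and 1 at least $\kappa_2r^2$ times on $[-r,r]^2$.

Fix a large $D$. By (G1) and (a), at most $(4M+o(1))r^2$ edges of $\tilde c[Dr]$ map into $[-2r,2r]^2$. So for some $s\in[2r,Dr)$, at most $Cr/D$ of them lie in $\tilde c[s+1]\setminus\tilde c[s]$. Each triangle of $\delta(\tilde c[s])$ contains an edge of this difference. Therefore $\deg_{\tilde c[s]}$ changes value across at most $Cr/D$ edges of the grid $[-r,r]^2$.

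By the isoperimetric inequality in a square, this function is constant off $Cr^2/D^2$ points. It differs from $\deg_{c[s]}$ at $o(r^2)$ points. For large $D$ this is a contradiction. ∎

**Lemma 6.5.** *Almost every crossing pair has infinite contact.*

*Proof.* Let $A_1,A_2$ cross with finite contact. If all but finitely many edges of each wall lay on one side of the other, some quadrant would have finite boundary. This is impossible, since all quadrants are infinite and $G$ is one-ended. After exchanging indices, $c=\delta A_1[A_2]$ and $\delta A_1\setminus c$ are therefore both infinite.

Both have finite coboundary. By tightness, every finite component of either set, under adjacency through triangles, meets that coboundary. So each has an infinite component. By Lemma 2.2, each has at least $\kappa r^2$ edges in $B_r$ for large $r$. By Lemma 2.1, $c$ differs from a cocycle by a finite set.

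If such pairs had positive measure, we could choose $\mathcal S$ on which these bounds are uniform. This contradicts Lemma 6.4. ∎

**Proposition 6.6.** *For some $n$, the pairwise crossing $n$-tuples form a null set.*

*Proof.* Suppose not. For every $n$ take a generic sequence of pairwise crossing $n$-tuples, all pairs having infinite contact. Let $\mathcal T_I\subset\{\pm\}^I$ index the thick $I$-cells. Besides (6.3), these sets have three properties.

*(i) Deleting a coordinate $j$ maps $\mathcal T_I$ onto $\mathcal T_{I\setminus\{j\}}$, for $|I|\ge3$.* By Lemma 6.2 and (6.2), a cell is thin exactly when both its subcells are.

*(ii) If $|I|=2$, all four cells are thick.* Otherwise Lemma 6.3, with $Q^{ij}=G$, gives $k_{ij}=o(k_{ij})$.

*(iii) Each half $\{\sigma\in\mathcal T_I:\sigma_i=\pm\}$ is connected in the Hamming cube.* Suppose a half splits into two nonempty parts with no Hamming edge between them. Let $Q_1,Q_2$ be the corresponding unions of cells. An edge of $\delta Q_a\setminus\delta A_i$ leaves a thin cell or belongs to two walls. There are $o(r^2)$ such edges in each $B_{Dr}$.

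So Lemma 6.4 applies to $c=\delta Q_1\cap\delta A_i$, which is disjoint from $\delta Q_2\cap\delta A_i$. Along a subsequence, one of $v_{Q_1}(r),v_{Q_2}(r)$ is $o(r^2)$. By (6.2) its cells are thin, a contradiction.

Read each $\mathcal T_I$ as a set of words. By Ramsey's theorem there are arbitrarily large subfamilies on which this set depends only on $|I|$. A diagonal argument gives sets $\mathcal L_k\subset\{\pm\}^k$, for $k\ge2$, with $|\mathcal L_k|\le Ck$ and properties (i)–(iii). Each $\mathcal L_k$ is realized by a generic sequence.

Call $+-$ and $-+$ *changes*. We claim that no concatenation $uv$ of two changes lies in $\mathcal L_4$. Otherwise, by (i), we can insert many letters before, between and after $u,v$. Deleting letters then shows that, for any $N$ and suitable letters $x,y,z$, all words
$$x^p\,u\,y^q\,v\,z^s,\qquad p+q+s=N,$$
lie in $\mathcal L_{N+4}$. They are distinct, since the first occurrence of $u$ determines $p$ and the last occurrence of $v$ determines $s$. This contradicts the linear bound.

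Next suppose $aba\in\mathcal L_3$ with $a\ne b$. Extend it at both ends. The claim forces the extension to be $aabaa$. Each Hamming neighbour of this word with middle letter $b$ contains two disjoint changes, so it is not in $\mathcal L_5$. By (iii), $aabaa$ is the only word of $\mathcal L_5$ with middle letter $b$. But (i) and (ii) give a word with $bb$ in positions 2 and 3, a contradiction.

Thus we have a generic sequence of triples whose cells $+-+$ and $-+-$ are both thin. Pass to a subsequence on which a fixed $k_{ij}$ is the largest, and let $l$ be the third index. For the two thin cells, the sets $Q^{ij}$ are $A_l^+$ and $A_l^-$. Lemma 6.3 gives $k_{ij}=o(k_{ij})$, a contradiction. ∎

## 7. Nested walls

A *convex chain* is a Borel set $\mathcal C\subset\Omega$ of finite positive measure that is convex for inclusion, and in which almost every pair is comparable.

**Lemma 7.1.** *Almost every pair in a convex chain has finite contact.*

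*Proof.* Incomparability is an open condition, so the conull subset $\mathcal C_0=\mathcal C\cap\operatorname{supp}(\mu|_{\mathcal C})$ is totally ordered. Since $\mu$ has no atoms, the coordinate $u(A)=\mu\{B\in\mathcal C:B\subset A\}$ sends $\mu|_{\mathcal C}$ to Lebesgue measure on an interval.

Suppose the lemma fails. By Lemma 5.1 there are $A\subset A'$ in $\mathcal C_0$, with $u(A)<u(A')$, and infinitely many $g$ with $gA,gA'\in\mathcal C_0$. By convexity and invariance of $\mu$, each such $g$ acts on $[u(A),u(A')]$ as a translation, modulo null sets.

Choose infinitely many of them, $g_1,g_2,\dots$, with almost equal translation amounts. The distinct elements $h_k=g_kg_1^{-1}$, $k\ge2$, then translate a common interval $J$ by amounts $|\alpha_k|\le|J|/100$.

A commutator of two $h_k$ preserves the part of $\mathcal C$ over the middle half of $J$. By Proposition 5.3 it is trivial. So $h_k=t^{a_k}$ for a single $t$. The same proposition gives $\alpha_k\ne0$.

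Since $|a_k|\to\infty$, two of these elements have different ratios $\alpha_k/a_k$. After taking inverses if necessary, call them $t^a,t^{a'}$, with translation amounts $\alpha>0>\alpha'$. Starting from the middle half of $J$, apply $t^a$ when the accumulated displacement is nonpositive, and $t^{a'}$ otherwise. The displacement always has absolute value at most $|J|/100$. After $j$ steps the exponent of $t$ is
$$n_j=j\,\frac{a'\alpha-a\alpha'}{\alpha-\alpha'}+O(1),$$
and the slope is nonzero. Hence $\mu(\mathcal C\cap t^n\mathcal C)\ge|J|/2$ for a set of $n$ of positive upper density. This contradicts (5.1). ∎

For $x\ne y$ put $[x,y]=\{A:x\in A,\ y\notin A\}$. This set is convex and has finite measure. Two of its members cross exactly when they are incomparable.

**Proposition 7.2.** *Almost no pair crosses.*

*Proof.* Choose an edge with $\mu[x,y]>0$. By Proposition 6.6 there is a largest $m\ge1$ such that the pairwise crossing $m$-tuples in $[x,y]$ have positive measure. By Fubini's theorem we can fix $m-1$ pairwise crossing members of $[x,y]$ such that the set $\mathcal C$ of members crossing them all has positive measure and almost no crossing pairs. Being incomparable with a fixed set is a convex condition, so $\mathcal C$ is a convex chain.

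By ergodicity, the translates of $\mathcal C$ cover almost all of $\Omega$. If crossing pairs have positive measure, they have positive measure in some $\mathcal C\times g\mathcal C$. Two applications of Jensen's inequality then give, for each $n$, a positive measure set of tuples
$$A_1\subset\dots\subset A_n\ \text{ in }\mathcal C,\qquad A'_1\subset\dots\subset A'_n\ \text{ in }g\mathcal C,$$
with every $A_a$ crossing every $A'_b$. Pairs from the same chain have finite contact, by Lemma 7.1. The other pairs have infinite contact, by Lemma 6.5.

Take a generic sequence. For large $n$, (6.3) shows that one of the $(n-1)^2$ cells
$$Q=(A_{a+1}\setminus A_a)\cap(A'_{b+1}\setminus A'_b)$$
is thin. Regard it as a cell for the set $I$ of its four indices. Along a subsequence, $k_I=k_{ij}\to\infty$ for a fixed crossing pair $i,j$.

A point near $W(A_a)$ and outside $A_{a+1}$ is also near $W(A_{a+1})$. The analogous statement holds for each of the four walls. By (G3), all but $O(1)$ points of $K_{ij}$ therefore lie in $Q^{ij}$. This contradicts Lemma 6.3. ∎

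### End of the proof of Theorem A

Crossing is an open condition, so no two members of $\operatorname{supp}\mu$ cross. Work inside this support. Every $[x,y]$ is now totally ordered.

For small $\eta>0$, consider the pairs $A\subset A'$ for which $\mathcal I=\{B:A\subset B\subset A'\}$ has measure in $(0,\eta)$. Put $c=\delta A\cap\delta A'$. By Lemma 7.1, $c$ is almost always finite. Each triangle of $\delta c$ can be ordered as $(x,y,z)$ with
$$x\in A,\qquad y\notin A',\qquad z\in A'\setminus A.$$

For an edge with $\mu[x,y]>0$, the pairs whose $c$ contains that edge have measure at least $\kappa\eta$. For a given triangle, the pairs whose $\delta c$ contains it have measure at most $C\eta^2$. Indeed, both members must lie within $\eta$ of the place in $[x,y]$ where membership of $z$ changes.

Apply Lemma 5.1, with $r\to\infty$, to the conditions "1 is a vertex of $c$" and "1 is a vertex of $\delta c$". We obtain a pair satisfying (W2), with $c$ finite and nonempty, such that
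$$|\delta c|\le C\eta|c|.\tag{7.1}$$

Divide $\delta c$ into clusters by joining triangles at distance at most $D$. Here $D$ is fixed, independently of $\eta$, so large that each cluster is a cocycle in $\mathsf C^2$. Define the *height* of a triangle $(x,y,z)$ of $\delta c$ to be $\mu\{B\in\mathcal I:z\notin B\}$.

The heights of $(x,y,z)$ and $(x',y',z')$ agree if $z=z'$. Otherwise they differ by $\mu([x,y]\cap[z,z'])$ or by $\mu([x,y]\cap[z',z])$, because a member of the chain $[x,y]$ that separates $z$ from $z'$ must lie between $A$ and $A'$. For triangles at distance at most $D$, these numbers belong to a fixed finite set, by invariance of $\mu$. Heights lie in $[0,\eta]$. So for small $\eta$ the height is constant on each cluster.

Modulo null sets, $\mathcal I$ is determined equivariantly by an ordered triangle $(x,y,z)$, its height $h$, and the number $\mu(\mathcal I)$. It consists of the final segment of measure $h$ in $\{B\in[x,y]:z\notin B\}$, together with the initial segment of measure $\mu(\mathcal I)-h$ in the rest of $[x,y]$.

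If some $g\ne1$ carried one ordered triangle of a cluster to another, it would therefore preserve $\mathcal I$, contrary to Proposition 5.3. Thus the size of each cluster is at most the number of $G$-orbits of ordered triangles.

Filling the clusters separately by Lemma 2.1 gives $c'$ with $\delta c'=\delta c$ and $|c'|\le C|\delta c|$. Tightness of $\delta A$ gives $|c|\le C|\delta c|$, with $C$ independent of $\eta$. For small $\eta$ this contradicts (7.1). Theorem A follows. ∎
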